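\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{cornn}{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\X}{\mathcal X}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\ba}{\mathbf a}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Escape of mass and Hecke eigenfunctions in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

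\begin{abstract}
Let $G$ be an isotropic adjoint simple group over $\Q$. We show that the mass of a cuspidal Hecke eigenfunction on a congruence quotient of $G(\R)$ decays exponentially in the cusps, uniformly in the eigenfunction. For general $G$ we assume a weak form of the Ramanujan--Arthur conjecture at a thin set of primes, which is available for holomorphic Siegel cusp forms of every degree. For all inner and outer forms of type $A$ no assumption is needed. As an application we prove arithmetic quantum unique ergodicity for non-degenerate sequences on $\SL_n(\Z)\backslash\SL_n(\R)/\SO(n)$ for every $n\geq3$, prime or not.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected $\Q$-simple algebraic group of adjoint type that is isotropic over $\Q$, and let $K_f$ be a compact open subgroup of $G(\A_f)$. The space
\[
 \X=G(\Q)\backslash G(\A)/K_f
\]
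is a finite union of non-compact homogeneous spaces $\Gamma\backslash G(\R)$, and we write $dx$ for its Haar probability measure. Fix a large finite set $S$ of primes, so that $G$ is reductive over $\Z[1/S]$ and $K_f=K_S\times\prod_{p\notin S}K_p$ with $K_p=G(\Z_p)$. By a \emph{Hecke form} we mean a cuspidal unit vector $\varphi\in L^2(\X)$ that is an eigenfunction of the spherical Hecke algebra at every $p\notin S$. Nothing is required at the real place. We ask whether the probability measures
\[
 \mu_\varphi=|\varphi|^2\,dx
\]
can lose mass in a weak* limit.

For measures invariant under a diagonal flow, the loss of mass is controlled by entropy. This was shown by Einsiedler, Kadyrov and Pohl \cite{EKP} in real rank one; see also \cite{ELMV,Mor}. Their criterion does not apply to the measures $\mu_\varphi$, which are not invariant. Soundararajan \cite{Sound} excluded escape of mass on the modular surface by an inequality for multiplicative functions, and so completed Lindenstrauss's proof \cite{Lin} of arithmetic quantum unique ergodicity there. Zaman \cite{Zaman} treated Hilbert modular varieties, and de Faveri and Shem-Tov \cite{dFST} a quotient of hyperbolic $4$-space. The question for groups of higher rank is raised by Silberman and Venkatesh in \cite{SV2}.

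Call a prime $p\notin S$ \emph{split} if $G$ splits over $\Q_p$. Let $\hat T$ be a maximal torus of the dual group, and fix a Weyl-invariant Euclidean norm on $X_*(\hat T)\otimes\R$. We say that $\varphi$ is \emph{$\theta$-Arthur} at a split prime $p$ if its Satake parameter is represented by
\[
 s\cdot p^{\mathsf h/2}\cdot p^{\nu}\in\hat T,\qquad \nu\in X_*(\hat T)\otimes\R,\quad\|\nu\|\leq\theta,
\]
where $s$ lies in the compact part of $\hat T$ and $\mathsf h$ is the neutral element of a possibly trivial $\mathfrak{sl}_2$-triple centralized by $s$ and $\nu$. Arthur's form of the Ramanujan conjecture \cite{ArthurU} predicts that every Hecke form is $0$-Arthur at every split prime.

The height $\height\colon\X\to[0,\infty)$ is defined in Section~\ref{sec:height}. It is a proper function, and on the modular surface it is a multiple of $\log y$ in the cusp. Our main result is the following.

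\begin{thmA}
There exist $\sigma,\theta>0$, and for every $x_0$ there exists $C$, such that
\begin{equation}\label{eq:main}
 \int_{\X}e^{\sigma\height}\,d\mu_\varphi\leq C
\end{equation}
for every Hecke form $\varphi$ which, for each $x\geq x_0$, is $\theta$-Arthur at no fewer than $\sqrt x$ split primes $p\leq x$.

If $G$ is of absolute type $A$, inner or outer, then there exist $\sigma,C>0$ such that \eqref{eq:main} holds for all Hecke forms.
\end{thmA}

In both cases every weak* limit of the measures $\mu_\varphi$ is a probability measure. The second case covers all unitary groups and all groups $\PGL_m(D)$ over number fields. It includes the non-compact congruence quotients of complex hyperbolic space in every dimension. For groups of other types we have not been able to remove the hypothesis. It does, however, allow non-tempered forms such as the Saito--Kurokawa and Ikeda lifts.

\begin{cornn}
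For every $g\geq1$ there exist $c,C>0$ with the following property. Let $F$ be a cuspidal Hecke eigenform of weight $k>g$ for $\mathrm{Sp}_{2g}(\Z)$, of Petersson norm one. Then the part $\{\det\operatorname{Im}Z>T\}$ of Siegel's fundamental domain has mass at most $CT^{-c}$ for the measure $(\det\operatorname{Im}Z)^k|F(Z)|^2\,d\mathrm{vol}$.
\end{cornn}

Indeed, by Arthur's classification \cite{ArthurE} the standard parameter of $F$ has the form $\bigoplus\pi_i[d_i]$, and the cuspidal representations $\pi_i$ are tempered at every prime; see \cite[\S8.2]{CL}. So $F$ is $0$-Arthur everywhere. This corollary depends on that classification and on its inputs. Nothing else in the paper does.

As an application of Theorem~A and of the local estimate in its proof, we determine the arithmetic quantum limits on the space of lattices.

\begin{thmB}
Let $n\geq3$.
\begin{enumerate}
\item Let $\mu$ be a weak* limit of measures $\mu_{\varphi_j}$, where the $\varphi_j$ are Hecke forms on $\SL_n(\Z)\backslash\SL_n(\R)$. If $\mu$ is invariant under the group $A$ of positive diagonal matrices, then $\mu$ is the Haar probability measure.
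\item Let $\psi_j$ be $L^2$-normalized Hecke--Maass cusp forms on the space $\SL_n(\Z)\backslash\SL_n(\R)/\SO(n)$, with spectral parameters $\nu_j\to\infty$. Suppose that every limit point of $\nu_j/\|\nu_j\|$ is regular. Then $|\psi_j|^2\,d\mathrm{vol}$ converges to the uniform probability measure.
\end{enumerate}
\end{thmB}

Silberman and Venkatesh \cite{SV2} proved the analogue for the compact quotients attached to division algebras of prime degree. For $\SL_n(\Z)$ with $n$ prime, Shem-Tov \cite{ST} showed that the limits are multiples of the uniform measure. When $n$ is composite, measure rigidity \cite{EKL} also allows the intermediate periodic orbits described in \cite{LW}. We exclude these in Section~\ref{sec:que}.

The proof of Theorem~A uses no Fourier expansion. In the cusp of a maximal parabolic subgroup, each split prime $p$ gives a contraction $U_p$ that shifts the height by a multiple of $\log p$. A Hecke form satisfies a recurrence $R_p(U_p)\varphi=0$ of bounded order. If $R_p$ has no small root, the recurrence forces some of the mass to be spread over several heights. Different primes act independently, so many primes spread the mass over a long range. For $I(\sigma)=\int e^{\sigma\height}d\mu_\varphi$ this gives the differential inequality $I'\gg I^{1+c}$ as soon as $I$ is large. Since $I$ is finite on a fixed interval, it cannot be large.

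It remains to exclude small roots. For Arthur parameters they do not occur, by the Kazhdan--Lusztig classification. In type $A$ we show that they can be discarded whatever the parameter is.

The idea of comparing masses at different heights through many primes is due to Soundararajan. Factorizations of Hecke polynomials over parabolic subgroups go back to Andrianov and Gritsenko \cite{And,Grit}, and the spreading argument follows Esseen's method \cite{Esseen} for sums of independent random variables. Lemma~\ref{lem:key} was suggested by the representation theory of the mirabolic group \cite{Bern}. Non-concentration of Hecke eigenfunctions on orbits of small subgroups was proved by amplification in \cite{STS}.

Throughout, $C$ and $c$ are positive constants that may change from line to line. They, and all implied constants, are independent of $\varphi$ and of the prime $p$. We absorb constant factors into $p^C$.

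\section{The height function}\label{sec:height}

Let $P_0$ be a minimal parabolic $\Q$-subgroup of $G$, let $A_0\subseteq P_0$ be a maximal $\Q$-split torus, and put $\mathfrak a=X_*(A_0)\otimes\R$. Let $\Delta$ be the set of simple roots and $(\varpi_\alpha)_{\alpha\in\Delta}$ the basis dual to the simple coroots. We take $S$ so large that the standard parabolic subgroups and their Levi decompositions are defined over $\Z[1/S]$.

Choose a maximal compact subgroup $\mathbf K$ of $G(\A)$ with $G(\A)=P_0(\A)\mathbf K$ and $\mathbf K_p=K_p$ for $p\notin S$. After passing to a finite cover of $\X$ we may assume that $K_f\subseteq\mathbf K$. Define $H\colon G(\A)\to\mathfrak a$ by $e^{\chi(H(bk))}=|\chi(b)|$ for $b\in P_0(\A)$, $k\in\mathbf K$ and all rational characters $\chi$ of $P_0$. We use two facts from reduction theory; see \cite[I.2]{MW} and \cite[\S5]{ArthurT}.
\begin{enumerate}
\item[(R1)] There is a Siegel set $\mathfrak S$ with $G(\A)=G(\Q)\mathfrak S$, and $\beta(H(g))\geq-C$ for $g\in\mathfrak S$ and $\beta\in\Delta$.
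\item[(R2)] If $\gamma\in P_0(\Q)wP_0(\Q)$, then $\varpi_\alpha(H(\gamma g))\leq\varpi_\alpha(wH(g))+C$ for all $g\in G(\A)$.
\end{enumerate}

Let $\xi\in\mathfrak a$ satisfy $\beta(\xi)=1$ for all $\beta\in\Delta$, and put $h_\alpha=\varpi_\alpha(H)/\varpi_\alpha(\xi)$. If $P_\alpha$ is the maximal parabolic subgroup attached to $\alpha$, then $h_\alpha$ is a function on the covering space
\[
 Y_\alpha=P_\alpha(\Q)\backslash G(\A)/K_f
\]
of $\X$. We lift measures and functions from $\X$ to $Y_\alpha$ without change of notation. The \emph{height} of $x=G(\Q)gK_f$ is
\[
 \height(x)=\max\Bigl(0,\ \sup_{\alpha\in\Delta,\ \gamma\in G(\Q)}h_\alpha(\gamma g)\Bigr).
\]

Write $\varpi_\alpha-w^{-1}\varpi_\alpha=\sum_\beta n_\beta\beta$, where $n_\beta\geq0$. Taking the inner product with $\varpi_\alpha$ shows that $n_\alpha>0$ unless $w$ fixes $\varpi_\alpha$. So for $g\in\mathfrak S$ and $\gamma\in G(\Q)\smallsetminus P_\alpha(\Q)$, the facts (R1) and (R2) give
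\begin{equation}\label{eq:bruhat}
 h_\alpha(\gamma g)\leq h_\alpha(g)-c\max\bigl(0,\alpha(H(g))\bigr)+C.
\end{equation}
In particular $\height=\max_\alpha h_\alpha+O(1)$ on $\mathfrak S$. Hence $\height$ is proper. The Haar measure of $\mathfrak S$ decays exponentially in $H$, so there is $\sigma_1>0$ with
\begin{equation}\label{eq:integrable}
 \int_\X e^{\sigma_1\height}\,dx<\infty.
\end{equation}

\begin{lemma}\label{lem:omega}
There exist $\kappa\in(0,1)$ and $C_0>0$ such that each of the sets
\[
 \Omega_\alpha=\{y\in Y_\alpha\mid h_\alpha(y)>(1-\kappa)\height(y)+C_0\}
\]
projects injectively to $\X$.
\end{lemma}

\begin{proof}
Let $g\in\mathfrak S$ have height $t$, and put $d_\beta=t-h_\beta(g)\geq0$. Then $H(g)=t\xi-\sum_\beta\varpi_\beta(\xi)d_\beta\beta^\vee$. Since $\alpha(\beta^\vee)\leq0$ for $\beta\neq\alpha$, we get $\alpha(H(g))\geq t-2\varpi_\alpha(\xi)d_\alpha$. Thus either $d_\alpha\geq t/(4\varpi_\alpha(\xi))$ or $\alpha(H(g))\geq t/2$. In both cases \eqref{eq:bruhat} gives $h_\alpha(\gamma g)\leq(1-\kappa)t+C_0$ for all $\gamma\notin P_\alpha(\Q)$, with suitable $\kappa$ and $C_0$.
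\end{proof}

\section{Hecke operators in the cusps}\label{sec:hecke}

Fix $\alpha\in\Delta$ and write $P=MN$, $Y$, $h$, $\Omega$ for $P_\alpha$, $Y_\alpha$, $h_\alpha$, $\Omega_\alpha$. Let $p$ be a split prime, and put $\delta(b)=|\det(\Ad b|_{\operatorname{Lie}N})|_p$ for $b\in P(\Q_p)$. Since $G(\Q_p)=P(\Q_p)K_p$, we have
\[
 Y=\hat Y/P(\Z_p),\qquad \hat Y=P(\Q)\backslash\bigl(G(\A^p)/K_f^p\times P(\Q_p)\bigr),
\]
where the superscript $p$ means that the place $p$ is omitted. The measure on $Y$ comes from the left Haar measure on $P(\Q_p)$. Therefore
\begin{equation}\label{eq:tau}
 \tau(b)F(y)=\delta(b)^{-1/2}F(yb)
\end{equation}
is a unitary representation of $P(\Q_p)$ on $L^2(\hat Y)$, and $L^2(Y)$ is its space of $P(\Z_p)$-fixed vectors. There is $c_\alpha>0$, independent of $p$, with
\begin{equation}\label{eq:cocycle}
 h(yb)=h(y)+c_\alpha\log\delta(b).
\end{equation}

Let $e$ be the average of $\tau$ over $N(\Z_p)$. Call a central element $u$ of $M(\Q_p)$ \emph{contracting} if $uN(\Z_p)u^{-1}\subsetneq N(\Z_p)$. It defines an operator
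\[
 U_p=e\,\tau(u)\colon L^2(Y)\to L^2(Y)
\]
of norm at most one. By \eqref{eq:cocycle},
\begin{equation}\label{eq:shift}
 e^{sh}U_pe^{-sh}=e^{s\ell_p}U_p\quad(s\in\CC),\qquad \ell_p=-c_\alpha\log\delta(u)\geq c_\alpha\log p.
\end{equation}
Both $U_p$ and $U_p^*$ are right convolutions at the place $p$. So they commute with $U_{p'}$ for $p'\neq p$.

Now let $\varphi$ be a bounded Hecke form, let $0\leq\sigma<\min(1,\sigma_1)$, and put
\begin{equation}\label{eq:f}
 I(\sigma)=\int_\X e^{\sigma\height}|\varphi|^2\,dx,\qquad f=1_\Omega\,e^{\sigma h/2}\varphi\in L^2(Y).
\end{equation}
We first show that $f$ inherits the relations satisfied by $\varphi$, up to an error involving a smaller exponent.

Call $b\in G(\Q_p)$ \emph{moderate} if it lies in $K_p\lambda(p)K_p$ for a cocharacter $\lambda$ of norm at most $C$. In that case $K_pbK_p/K_p$ has at most $p^C$ elements. Moreover, right translation by $b$ changes each $h_\beta$, and hence $\height$, by at most $C\log p$.

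\begin{lemma}\label{lem:cutoff}
Let $DF(y)=\int F(yb)\,d\omega(b)$, where $\omega$ is a complex measure of total variation at most $p^C$ supported on moderate elements of $P(\Q_p)$. If $D\varphi=0$, then
\[
 \|e^{\sigma h/2}De^{-\sigma h/2}f\|^2\leq p^CI((1-\kappa)\sigma).
\]
\end{lemma}

\begin{proof}
The function to be estimated is
\[
 y\longmapsto e^{\sigma h(y)/2}\int\bigl(1_\Omega(yb)-1_\Omega(y)\bigr)\varphi(yb)\,d\omega(b).
\]
By Minkowski's inequality it suffices to treat a single $b$. If the bracket is non-zero, then one of $y$ and $yb$ lies outside $\Omega$, so $h(y)\leq(1-\kappa)\height(yb)+C\log p$. With $\Psi=e^{(1-\kappa)\sigma\height}|\varphi|^2$, the squared norm is therefore at most
\[
 p^C\int_{\hat Y}\bigl(1_\Omega(yb)+1_\Omega(y)\bigr)\Psi(yb)\,dy
 \leq p^C\int_\Omega\Bigl(\Psi(y)+\sum_{g\in K_pbK_p/K_p}\Psi(yg)\Bigr)dy.
\]
The last integrand is a function on $\X$. By Lemma~\ref{lem:omega} the right side is at most $p^C\int_\X\Psi$.
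\end{proof}

Choose a split torus $T\subseteq M$ and a Borel subgroup $B$ with $T\subseteq B\subseteq P$, both over $\Z_p$, with $T$ maximal. The \emph{exponents} of an irreducible representation of $G(\Q_p)$ are the characters of $T(\Q_p)$ that occur in its normalized Jacquet module along $B$.

\begin{lemma}\label{lem:exponents}
Let $\pi$ be an irreducible spherical representation with Satake parameter $sp^{\mathsf h/2}p^\nu$ as in the introduction. Then $|\chi(\lambda(p))|\geq p^{-\|\nu\|\|\lambda\|}$ for every exponent $\chi$ of $\pi$ and every dominant cocharacter $\lambda$.
\end{lemma}

\begin{proof}
Suppose first that $\nu=0$, and allow any split reductive group with connected center. We use the known fact that the Aubert dual of $\pi$ is then tempered. Indeed, the dual is the generic constituent of the unramified principal series. Its Kazhdan--Lusztig parameter is the dense orbit in $\{X\mid\Ad(sp^{\mathsf h/2})X=pX\}$; see \cite{BM} and \cite[\S10]{Reeder}. This orbit contains the nilpositive element of the triple, so the dual is tempered by \cite[Theorem~8.2]{KL}.

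Aubert duality acts on exponents by the longest Weyl element \cite{Aubert}. The exponents of a tempered representation have modulus at most one at $\lambda(p)$ for dominant $\lambda$, by Casselman's criterion. Hence $|\chi(\lambda(p))|\geq1$.

In general we may take $\nu$ dominant. Let $L$ be the standard Levi subgroup dual to the centralizer of $\nu$, and let $\pi_L$ be its spherical representation with parameter $sp^{\mathsf h/2}$. Then $\pi$ is a subquotient of the representation induced from $\pi_L$ twisted by $p^\nu$. By the geometric lemma \cite{BZ},
\[
 |\chi(\lambda(p))|=|\chi_L(\lambda'(p))|\,p^{\langle\nu,\lambda'\rangle}
\]
for an exponent $\chi_L$ of $\pi_L$ and a Weyl conjugate $\lambda'$ of $\lambda$ that is dominant for $L$. Now apply the first case to $L$.
\end{proof}

We will use the following normalization twice. Let $U$ be an operator of norm at most one and $R$ a monic polynomial of degree at most $d$. Since $\|(U-z)^{-1}\|\leq1$ for $|z|>2$, deleting the roots of modulus greater than $2$ does not increase $\|R(U)f\|$. Multiplying by a power of $X-1$ then makes the degree exactly $d$, at the cost of a factor $2^d$.

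\begin{prop}\label{prop:recurrence}
There exist $d\geq1$ and $C,c>0$ with the following property. Let $f\neq0$ be as in \eqref{eq:f}, with $\sigma\leq c$, and suppose that $\eps=I((1-\kappa)\sigma)^{1/2}/\|f\|\leq1$. Let $p$ be a split prime. Assume that $\varphi$ is $\theta$-Arthur at $p$, or that $G$ is of type $A$ and $\theta=0$. Then there are a contracting $u$ and a monic polynomial $R_p$ of degree $d$, with all its roots in the annulus
\[
 C^{-1}p^{-C(\sigma+\theta)}\leq|z|\leq2,
\]
such that $\|R_p(U_p)f\|\leq p^C\eps^c\|f\|$.
\end{prop}

\begin{proof}[Proof under the first assumption]
Fix a cocharacter $\lambda$ of the center of $M$, defined over $\Q$, with positive weights on $N$, and take $u=\lambda(p)$. Being a Hecke eigenfunction, $\varphi$ generates an irreducible unitary spherical representation $\pi$ of $G(\Q_p)$. The operator
\[
 \delta(u)^{-1/2}\int_{N(\Z_p)}\pi(nu)\,dn
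\]
preserves the space of vectors fixed by the Iwahori subgroup of $B$. This space has bounded dimension. It maps isomorphically onto the Jacquet module, where the operator becomes the normalized action of $u$ \cite{Cass}. So its characteristic polynomial $R$ has bounded degree, and by Lemma~\ref{lem:exponents} its roots satisfy $p^{-C\theta}\leq|z|\leq p^C$.

Restricting to $\hat Y$ we obtain the pointwise identity $R(U_p)\varphi=0$. Lemma~\ref{lem:cutoff} and \eqref{eq:shift} give $\|R(e^{\sigma\ell_p/2}U_p)f\|\leq p^C\eps\|f\|$. As $\ell_p\leq C\log p$, it remains to make $R(e^{\sigma\ell_p/2}X)$ monic and to normalize it as above.
\end{proof}

\section{Recurrences for groups of type $A$}\label{sec:typeA}

This section is local, and its constants depend only on $n$. Let $P=MN\subseteq\GL_n(\Q_p)$ be the group of block upper triangular matrices with blocks of sizes $n_1,\dots,n_q$, where $q\geq2$. Put
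\[
 l=n_q,\qquad k=n-l,\qquad u=\diag(p1_k,1_l).
\]
Let $\tau$ be any unitary representation of $P$ that is trivial on scalars. Let $\HH\subseteq\KK$ be the spaces of vectors fixed by $P(\Z_p)$ and by $M(\Z_p)$, respectively. As before, $e$ is the average over $N(\Z_p)$ and $U=e\tau(u)|_\HH$.

Let $\chi(b)=\prod_s\alpha_s^{v_p(\det b_s)}$, where $b_s$ is the $s$th diagonal block of $b$. We assume that
\[
 \prod_s\alpha_s^{n_s}=1,\qquad \Lambda^{-1}\leq\alpha_s\leq\Lambda,\qquad 1\leq\Lambda\leq p.
\]
For $0\leq m\leq n$ define the Hecke operator $T_m$ on $\HH$ by
\[
 T_m=p^{-m(n-m)/2}\sum_L\delta(b_L)^{1/2}\chi(b_L)\tau(b_L).
\]
Here $L=b_L\Z_p^n$, with $b_L\in P$, runs over the lattices $p\Z_p^n\subseteq L\subseteq\Z_p^n$ of index $p^m$. Note that $T_0=T_n=1$.

\begin{prop}\label{prop:local}
Let $f\in\HH$ be a unit vector with $\|T_mf-\lambda_mf\|\leq\eps$ for $0<m<n$, where $\lambda_m\in\CC$ and $0<\eps\leq1$. Then there is a monic polynomial $R$ of degree $d=d(n)$, with all its roots in $C^{-1}\Lambda^{-C}\leq|z|\leq2$, such that $\|R(U)f\|\leq p^C\eps^c$.
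\end{prop}

The point is that the lower bound for the roots depends neither on $p$ nor on the $\lambda_m$.

We begin with an inequality for a single block. Given a unitary representation $\tau$ of $\GL_k(\Q_p)$, for any $k$, define operators on its $\GL_k(\Z_p)$-fixed vectors by
\[
 a_i=p^{-i(k-i)/2}\sum_L\tau(b_L),\qquad \ba(t)=\sum_{i=0}^k(-t)^ia_i,
\]
where $L=b_L\Z_p^k$ runs over the lattices $p\Z_p^k\subseteq L\subseteq\Z_p^k$ of index $p^i$. These operators commute, $a_k$ is unitary, and $a_i^*=a_{k-i}a_k^{-1}$. In particular $\ba(t)$ is normal.

\begin{lemma}\label{lem:key}
Let $\tau$ be a unitary representation of $\GL_k(\Q_p)\ltimes\Q_p^k$, and let $E$ be the average over $\Z_p^k$. If $g$ is fixed by $\GL_k(\Z_p)\ltimes\Z_p^k$, then for all $t\in\CC$,
\[
 \|(1-E)\ba(t)g\|\leq|t|\,\|\ba(t)g\|.
\]
\end{lemma}

\begin{proof}
Put $v_i=(1-E)a_ig$, so that $v_0=0$. We claim that
\begin{equation}\label{eq:gram}
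 \langle v_i,v_j\rangle=\langle v_{k+1-j},v_{k+1-i}\rangle\qquad(1\leq i,j\leq k).
\end{equation}
The lemma follows from this and from normality, because then
\[
 \Bigl\|\sum_{i=1}^k(-t)^iv_i\Bigr\|=\Bigl\|\sum_{i=1}^k(-\bar t)^iv_{k+1-i}\Bigr\|=|t|\,\|(1-E)a_k\ba(t)^*g\|.
\]

For a lattice $L=b\Z_p^k$ put $g_L=\tau(b)g$, and let $E_L$ be the average over $L$. Then $E_Lg_L=g_L$. Consider triples of lattices $(L,L',O)$ with $pO\subseteq L,L'\subseteq O$. Their orbits under $\GL_k(\Q_p)$ are classified by
\[
 r=\dim\frac{L+L'}{L},\qquad r'=\dim\frac{L+L'}{L'},\qquad m=\dim\frac{O}{L+L'},
\]
with dimensions taken over $\mathbb F_p$. So the number
\[
 \Phi=\langle(1-E_O)g_L,g_{L'}\rangle=\langle(E_{L+L'}-E_O)g_L,g_{L'}\rangle
\]
depends only on $r,r',m$.

For fixed $L$ and $L'$, the possible $O$ correspond to the $m$-dimensional subspaces of $W=p^{-1}(L\cap L')/(L+L')$, which has dimension $w=k-r-r'$. The operator $E_{L+L'}-E_O$ is the sum of the isotypic projections for the characters of $W$ that are non-trivial on $O$. A given non-trivial character is non-trivial on a proportion $(1-p^{-m})/(1-p^{-w})$ of these subspaces. Averaging over $O$ shows that
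\[
 \Phi=(1-p^{-m})\Psi(r,r')
\]
with $\Psi$ independent of $m$.

Write $[m]!=\prod_{i=1}^m(p^i-1)/(p-1)$. For $O=\Z_p^k$, the number of pairs $(L,L')$ with invariants $r,r',m$ is
\[
 \frac{[k]!\,p^{rr'}}{[m]!\,[r]!\,[r']!\,[w-m]!}.
\]
These pairs contribute to $\langle v_i,v_j\rangle$ for $i=m+r$ and $j=m+r'$. We have $(1-p^{-m})/[m]!=(p-1)p^{-m}/[m-1]!$ for $m\geq1$, and $2m=i+j-r-r'$. Hence
\[
 \langle v_i,v_j\rangle=p^{-\frac12 i(k+1-i)-\frac12 j(k+1-j)}\sum_{r,r'}\frac{\Psi_1(r,r')}{[m-1]!\,[w-m]!},
\]
where $\Psi_1$ does not depend on $i$ and $j$. The sum runs over $r,r'\geq0$ such that $r-r'=i-j$ and $m=i-r$ lies in $[1,w]$. The substitution $(i,j)\mapsto(k+1-j,k+1-i)$ preserves $i-j$ and the factor in front, and it replaces $m$ by $w+1-m$. This proves \eqref{eq:gram}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
\emph{Step 1: The Hecke polynomial.} Let $\ba_s(t)=\sum_i(-t)^ia_{s,i}$ be the polynomial $\ba(t)$ of the $s$th block, acting on $\KK$. Consider the lattices $L$ in the definition of $T_m$ that have given graded pieces, of indices $p^{i_s}$. They form one $N(\Z_p)$-orbit, of size $\prod_{s<s'}p^{i_s(n_{s'}-i_{s'})}$, and they satisfy $\delta(b_L)=\prod_{s<s'}p^{i_{s'}n_s-i_sn_{s'}}$. Collecting the powers of $p$ gives
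\begin{equation}\label{eq:factor}
 \sum_{m=0}^n(-t)^mT_m=e\,\ba_1(\alpha_1t)\cdots\ba_q(\alpha_qt)\quad\text{on }\HH.
\end{equation}

Abbreviate $\ba_s=\ba_s(\alpha_st)$. We claim that
\begin{equation}\label{eq:reverse}
 \|\ba_1\cdots\ba_qf\|\leq2^n\|e\,\ba_1\cdots\ba_qf\|\qquad\text{for }|t|\leq1/(2n\Lambda).
\end{equation}
Let $N_s\subseteq N$ be the subgroup given by the $s$th block row, and let $e_s$ be the average over $N_s(\Z_p)$. The $e_s$ commute, and $e=e_1\cdots e_{q-1}$. Since $\ba_s$ commutes with $e_{s'}$ for $s'>s$, we have
\[
 e_{s+1}\cdots e_{q-1}\ba_1\cdots\ba_qf=\ba_sg,\qquad g=e_{s+1}\cdots e_{q-1}\prod_{s'\neq s}\ba_{s'}f.
\]
The vector $g\in\KK$ is fixed by $N_s(\Z_p)$. Indeed, the blocks $s'<s$ commute with $N_s$. For $s'>s$, an integral matrix $b$ in block $s'$ satisfies $bN_s(\Z_p)b^{-1}\supseteq N_s(\Z_p)$.

Now $N_s$ is a sum of fewer than $n$ copies of $\Q_p^{n_s}$. Applying Lemma~\ref{lem:key} to each copy gives
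\[
 \|(1-e_s)\ba_sg\|^2\leq n|\alpha_st|^2\|\ba_sg\|^2\leq\tfrac14\|\ba_sg\|^2.
\]
So $\|\ba_sg\|\leq2\|e_s\ba_sg\|$. Combining these inequalities for $s=q-1,\dots,1$ proves \eqref{eq:reverse}.

\smallskip
\emph{Step 2: A commuting family.} Let $N'\subseteq N$ be the last block column. Write $e=e'e''$, where $e'$ averages over $N'(\Z_p)$ and $e''$ over $N\cap\GL_k(\Z_p)$. Put $\beta=\alpha_q$, and define operators on $e''\KK$ by
\[
 \sum_{i=0}^k(-t)^i\tilde a_i=e''\ba_1(\alpha_1t)\cdots\ba_{q-1}(\alpha_{q-1}t),\qquad \tilde b_j=\beta^{-j}a_{q,j}^*.
\]
By \eqref{eq:factor} for $\GL_k$, the $\tilde a_i$ are Hecke operators of $\GL_k$ on a representation induced from $P\cap\GL_k$. So they commute with each other, and they clearly commute with the $\tilde b_j$. Moreover
\[
 \tilde a_k=\tilde b_l=\beta^{-l}\tau(u),\qquad \tilde a_k\,\ba_q(\beta t)=\sum_j(-t)^j\tilde b_{l-j}.
\]

Each $\tilde a_i$ and $\tilde b_j$ is a combination of operators $\tau(b)$ with $bN'(\Z_p)b^{-1}\subseteq N'(\Z_p)$, and for these $e'\tau(b)e'=e'\tau(b)$. Hence $x\mapsto e'x|_\HH$ is multiplicative on the algebra generated by the $\tilde a_i$ and $\tilde b_j$. Their images $A_i$ and $B_j$ commute and have norm at most $p^C$. Put $Z=A_k=B_l=\beta^{-l}U$ and
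\begin{gather*}
 \mathbf A(t)=\sum_i(-t)^iA_i,\qquad \mathbf B(t)=\sum_j(-t)^jB_j,\\
 \mathbf B^\flat(t)=\sum_j(-t)^jB_{l-j},\qquad Q(t)=\sum_m(-t)^m\lambda_m,
\end{gather*}
where $\lambda_0=\lambda_n=1$. Note that $|\lambda_m|\leq p^C$.

Applying $Z$ to \eqref{eq:factor} gives
\begin{equation}\label{eq:rel1}
 \|\mathbf A(t)\mathbf B^\flat(t)f-Q(t)Zf\|\leq p^C\eps\qquad(|t|\leq1).
\end{equation}
Next, $\mathbf A(t)\mathbf B(\beta^2\bar t)f=e\,\ba_1\cdots\ba_{q-1}\ba_q^*f$. Since the $\ba_s$ commute and are normal, this vector has norm at most $\|\ba_1\cdots\ba_qf\|$. With $\rho=1/(4n\Lambda^2)$, we obtain from \eqref{eq:factor} and \eqref{eq:reverse} that
\begin{equation}\label{eq:rel2}
 \|\mathbf A(t)\mathbf B(\beta^2\bar t)f\|\leq2^n(|Q(t)|+n\eps)\qquad(|t|\leq2\rho).
\end{equation}

\smallskip
\emph{Step 3: A first recurrence.} Call $Z$, the $A_i$ with $0<i<k$ and the $B_j$ with $0<j<l$ the \emph{generators}. For the moment regard them and the $\lambda_m$ as indeterminates over $\Q$. Let $\mathfrak j$ be the ideal generated by the coefficients of $\mathbf A\mathbf B^\flat-ZQ$.

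Modulo $\mathfrak j+(Z)$ we have $\mathbf A\mathbf B^\flat=0$. As $\mathbf A(0)=1$ and $\mathbf B^\flat$ has leading coefficient $\pm1$, this forces $1=0$. So $Z$ is a unit modulo $\mathfrak j$, and
\[
 Q=(\mathbf A/Z)\,\mathbf B^\flat,\qquad t^nQ(1/t)=\bigl(t^k\mathbf A(1/t)\bigr)\bigl(t^l\mathbf B^\flat(1/t)/Z\bigr)
\]
are factorizations into polynomials that are monic up to sign. The coefficients of the factors are therefore integral over $\Q[\lambda_1,\dots,\lambda_{n-1}]$. Thus there is a monic polynomial $\Pi$ over this ring, depending only on $n$ and $k$, with $\Pi(X)\in\mathfrak j$ for every generator $X$.

Returning to operators, we conclude from \eqref{eq:rel1} that
\begin{equation}\label{eq:Pi}
 \|\Pi(X)f\|\leq p^C\eps\qquad\text{for every generator }X.
\end{equation}
The roots of $\Pi$ have modulus at most $p^C$. Let $\eta=c_0\rho^l$, where $c_0=c_0(n)$ is chosen in Step~5. Write $\Pi=\Pi_1\Pi_2$, where $\Pi_2$ collects the roots of modulus less than $\eta$. It suffices to prove that
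\begin{equation}\label{eq:goal}
 \|\Pi_1(Z)f\|\leq p^C\eps^c.
\end{equation}
We then make $\Pi_1(\beta^{-l}X)$ monic and normalize it as in Section~\ref{sec:hecke}.

\smallskip
\emph{Step 4: An approximate joint eigenvector.} Form the list of all linear factors of $\Pi_2(Z)$, and of $\Pi(X)$ for the other generators $X$, with multiplicity. Its length is at most $J=n\deg\Pi$. Let $K=4n+2$ and define $\gamma$ by $\gamma^{K^{J+1}}=\eps$. We may assume that $\gamma\leq p^{-C_1}$ for a constant $C_1$ as large as we wish, since otherwise \eqref{eq:goal} is trivial. We suppose that $\|\Pi_1(Z)f\|\geq\gamma$ and derive a contradiction.

Choose a sublist of maximal length $j$ whose product, applied to $\Pi_1(Z)f$, gives a vector $g$ with $\|g\|\geq\gamma^{K^j}$. Put $\gamma_1=\gamma^{K^j}$, so that $\eps\leq\gamma_1^K$. By \eqref{eq:Pi}, for each generator $X$ some factor $X-x(X)$ of the list has not been used. By maximality, $\|(X-x(X))g\|<\gamma_1^K$. The number $z=x(Z)$ satisfies $|z|<\eta$.

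If $F$ is a polynomial of bounded degree in the generators, with coefficients at most $p^C$, then
\[
 |F(x)|\,\gamma_1\leq\|Fg\|+p^C\gamma_1^K\leq p^C(\|Ff\|+\gamma_1^K).
\]
Let $\mathsf a,\mathsf b,\mathsf b^\flat$ be the scalar polynomials obtained from $\mathbf A,\mathbf B,\mathbf B^\flat$ by substituting $x$. Let $\mathsf c$ be the polynomial $\mathsf c(t)=\overline{\mathsf b(\beta^2\bar t)}$. Then \eqref{eq:rel1} and \eqref{eq:rel2} give, for $|t|\leq2\rho$,
\begin{equation}\label{eq:scalar}
 |\mathsf a\mathsf b^\flat-zQ|\leq\gamma_1,\qquad |\mathsf a\mathsf c|\leq\gamma_1^{-2}|Q|+\gamma_1^{4n}.
\end{equation}

\smallskip
\emph{Step 5: The number $z$ is not small.} Let $D$ be the monic polynomial formed from the zeros of $Q$ in $|t|\leq\rho$. Divide with remainder, $\mathsf a\mathsf c=DD_1+D_2$. Let $\mathcal C$ be the boundary of the union of the discs of radius $\gamma_1^4$ about the zeros of $D$. By Hermite's formula,
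\[
 D_2(t)=\frac1{2\pi i}\int_{\mathcal C}\frac{\mathsf a(\zeta)\mathsf c(\zeta)}{D(\zeta)}\cdot\frac{D(\zeta)-D(t)}{\zeta-t}\,d\zeta.
\]
On $\mathcal C$ we have $|\zeta|\leq2\rho$, $|D|\geq\gamma_1^{4n}$ and $|Q/D|\leq p^C$. So \eqref{eq:scalar} gives $|D_2|\leq p^C\gamma_1^2\leq\frac12$ on the unit disc. Since $\mathsf a(0)=\mathsf c(0)=1$, it follows that $|D(0)D_1(0)|\geq\frac12$.

Let $\|\cdot\|_\rho$ be the supremum norm on $|t|\leq\rho$. On polynomials of degree at most $n$ it is multiplicative up to constants depending only on $n$. Since $Q/D$ has no zero in this disc and $Q(0)=1$, we have $\|Q/D\|_\rho\leq2^n/|D(0)|\leq2^{n+1}\|D_1\|_\rho$. Therefore
\[
 \|Q\|_\rho\ll\|DD_1\|_\rho\ll\|\mathsf a\|_\rho\|\mathsf c\|_\rho.
\]
Up to sign and order, $\mathsf b$ and $\mathsf b^\flat$ have the same coefficients. As $\beta^2\rho\leq1$, Cauchy's estimate gives $\|\mathsf c\|_\rho\leq n\rho^{-l}\|\mathsf b^\flat\|_\rho$. Using \eqref{eq:scalar} once more, and $\|Q\|_\rho\geq1$, we find
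\[
 \rho^l\|Q\|_\rho\ll\|\mathsf a\mathsf b^\flat\|_\rho\leq(|z|+\gamma_1)\|Q\|_\rho.
\]
So $|z|+\gamma_1\geq2c_0\rho^l$ for some $c_0>0$ depending only on $n$, and this is our choice of $c_0$. Since $|z|<\eta$, and $\gamma_1<\eta$ when $C_1$ is large, we have a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:recurrence} in type $A$]
At a split prime, $G$ is a product of copies of $\PGL_n$ over $\Z_p$, and we may take $P$ to be a product of standard parabolic subgroups. Choose a factor in which $P$ is proper, and restrict the representation \eqref{eq:tau} to it. By \eqref{eq:cocycle}, conjugating the Hecke operators of this factor by $e^{\sigma h/2}$ gives the operators $T_m$ above, with $\chi=\delta^{-c_\alpha\sigma/2}$. So we can take $\Lambda=p^{C\sigma}$. By Lemma~\ref{lem:cutoff}, $f/\|f\|$ is an eigenvector of the $T_m$ up to an error $p^C\eps$. If this error is at most one, Proposition~\ref{prop:local} applies. Otherwise $R_p=(X-1)^d$ will do.
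\end{proof}

\section{Spreading of the height}\label{sec:spread}

We now combine the recurrences at many primes.

\begin{lemma}\label{lem:spread}
Let $h$ be a real function on a measure space $Y$. Let $U_1,\dots,U_m$ be operators of norm at most one on $L^2(Y)$ such that $U_i$ commutes with $U_j$ and $U_j^*$ for $i\neq j$. Suppose that $e^{ith}U_je^{-ith}=e^{it\ell_j}U_j$ for $t\in\R$, where $\ell_j\geq\ell>0$. Let $d\geq1$ and $\gamma=m^{-1/(8d^2)}$.

Let $f$ be a unit vector with $\|R_j(U_j)f\|\leq m^{-3}$ for all $j$, where $R_j$ is monic of degree $d$ with its roots in $\gamma\leq|z|\leq2$. Then
\[
 \int_{\{|h-h_0|\leq1\}}|f|^2\ll_{d,\ell}\gamma\qquad\text{for every }h_0\in\R.
\]
\end{lemma}

\begin{proof}
We may assume that $m$ is large. Let $E_j$ be the spectral projection of $R_j(U_j)^*R_j(U_j)$ for the interval $[0,m^{-2}]$. Then $E_j^t=e^{ith}E_je^{-ith}$ is the corresponding projection for $R_j(e^{it\ell_j}U_j)$. Both lie in the von Neumann algebra generated by $U_j$, and these algebras commute for different $j$. Since $\|(1-E_j)f\|\leq m^{-2}$, we have $\|f-E_1\cdots E_mf\|\leq1/m$. Hence
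\begin{equation}\label{eq:char}
 |\langle e^{ith}f,f\rangle|\leq\frac2m+\prod_{j=1}^m\|E_jE_j^t\|.
\end{equation}

Call $t$ \emph{good} for $j$ if $|z-e^{-it\ell_j}z'|\geq\gamma^2$ for all roots $z,z'$ of $R_j$. Since $|z'|\geq\gamma$, failure of this inequality confines $t\ell_j$ modulo $2\pi$ to an arc of length $O(\gamma)$. So the $t\in[-1,1]$ that are not good for $j$ have measure $O(\gamma)$.

If $t$ is good for $j$, the resultant of $R_j(X)$ and $R_j(e^{it\ell_j}X)$ has modulus at least $\gamma^{2d^2}=m^{-1/4}$. Thus
\[
 1=F_1(X)R_j(X)+F_2(X)R_j(e^{it\ell_j}X)
\]
with polynomials $F_1,F_2$ of degree less than $d$ and coefficients $O(m^{1/4})$. Let $v$ and $v'$ be unit vectors in the ranges of $E_j$ and $E_j^t$. Substituting $U_j$ and applying the identity to $v$ gives
\[
 1\ll m^{1/4}\bigl(m^{-1}+\|v-v'\|\bigr).
\]
So $\|v-v'\|\gg m^{-1/4}$ for all such $v$ and $v'$, and therefore $\|E_jE_j^t\|\leq1-cm^{-1/2}$.

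By Markov's inequality, every $t\in[-1,1]$ outside a set of measure $O(\gamma)$ is good for at least $m/2$ indices. For such $t$ the product in \eqref{eq:char} is at most $e^{-c\sqrt m}$. Hence $\int_{-1}^1|\langle e^{ith}f,f\rangle|\,dt\ll\gamma$. The lemma follows because $\int_{-1}^1(1-|t|)e^{itx}\,dt$ is non-negative for all real $x$ and at least $\frac12$ for $|x|\leq1$.
\end{proof}

\section{Estimate of the mass in the cusps and proof of Theorem~A}\label{sec:proofA}

In type $A$ we put $\theta=0$ and call every split prime \emph{admissible}. In the general case we call a split prime admissible if $\varphi$ is $\theta$-Arthur at it. By Chebotarev's theorem or by hypothesis, there are at least $\sqrt x$ admissible primes up to $x$, for every $x\geq x_0$.

\begin{prop}\label{prop:ode}
Suppose that $\sigma_0\in(0,\sigma_1)$ and $\theta$ are sufficiently small. Then there are $c_1,c_2>0$, and $I_0$ depending also on $x_0$, such that for every bounded Hecke form as above and every $\sigma\in(0,\sigma_0]$ with $I(\sigma)\geq I_0$,
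\[
 I'(\sigma)\geq c_2I(\sigma)^{1+c_1}.
\]
\end{prop}

\begin{proof}
By \eqref{eq:integrable}, the function $I$ is finite and smooth on $[0,\sigma_1)$. Write $I=I(\sigma)$. Every point of $\X$ of large height has a lift $y$ in some $\Omega_\alpha$ with $h_\alpha(y)\geq\height(y)-1$. So, if $I_0$ is large, there is $\alpha$ for which the function $f$ in \eqref{eq:f} satisfies $\|f\|^2\gg I$. By H\"older's inequality $I((1-\kappa)\sigma)\leq I^{1-\kappa}$. Thus $\eps\ll I^{-\kappa/2}$ in Proposition~\ref{prop:recurrence}.

Let $x=I^{c_3}$, and let $m\in[\sqrt x,x]$ be the number of admissible primes $p\leq x$. Choose $c_3>0$ so small that the errors $p^C\eps^c$ in Proposition~\ref{prop:recurrence} are at most $m^{-3}$ when $I_0$ is large. The roots of the polynomials $R_p$ have modulus at least $C^{-1}x^{-C(\sigma_0+\theta)}$. This exceeds $m^{-1/(8d^2)}$ provided that $C(\sigma_0+\theta)<1/(16d^2)$ and $I_0$ is large.

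By \eqref{eq:shift} we can apply Lemma~\ref{lem:spread}. It shows that each interval of values of $h$ of length $2$ carries a proportion $O(I^{-c_1})$ of $\|f\|^2$, where $c_1=c_3/(16d^2)$. Since $h>0$ on $\Omega$, at least half of $\|f\|^2$ lies where $h\gg I^{c_1}$. Finally, Lemma~\ref{lem:omega} and the inequality $\height\geq h$ give
\[
 I'(\sigma)=\int_\X\height\cdot e^{\sigma\height}|\varphi|^2\,dx\geq\int_\Omega h|f|^2\gg I^{1+c_1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~A]
Suppose first that $\varphi$ is bounded. If $I(\sigma_0/2)\geq I_0$, then $I\geq I_0$ on $[\sigma_0/2,\sigma_0]$. By Proposition~\ref{prop:ode}, the positive function $I^{-c_1}$ has derivative at most $-c_1c_2$ on this interval. Hence $I(\sigma_0/2)^{-c_1}\geq c_1c_2\sigma_0/2$. This proves \eqref{eq:main} with $\sigma=\sigma_0/2$.

For general $\varphi$, convolve with an approximate identity in $C_c^\infty(G(\R))$. The resulting functions have the same Hecke eigenvalues and converge to $\varphi$ in $L^2$. They are bounded because $\varphi$ is cuspidal \cite[I.2]{MW}. Fatou's lemma completes the proof.
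\end{proof}

\section{Quantum limits on the space of lattices}\label{sec:que}

Let $G=\PGL_n$ and $K_f=G(\hat\Z)$, so that $\X=\Gamma\backslash\SL_n(\R)$ with $\Gamma=\SL_n(\Z)$. For a real diagonal matrix $z$ put
\[
 \X_z=\{\Gamma g\mid gzg^{-1}\text{ has rational entries}\}.
\]
We will see that these sets contain all intermediate periodic orbits.

\begin{prop}\label{prop:noncon}
Let $\mu$ be a weak* limit of measures $\mu_{\varphi_j}$, where the $\varphi_j$ are Hecke forms. If $z$ is not scalar, then $\mu(\X_z)=0$.
\end{prop}

\begin{proof}
Suppose that $\mu(\X_z)>0$. Fix a rational matrix $\zeta$ conjugate to $z$, and let $G_\zeta\subseteq G(\Q)$ be the image of its centralizer in $\GL_n(\Q)$. Consider the covering $Y=G_\zeta\backslash G(\A)/K_f$ of $\X$ and its closed subset
\[
 Y_z=\{g\mid g_\infty^{-1}\zeta g_\infty=z\}.
\]
This subset is a union of Hecke orbits. Rational matrices that are conjugate over $\R$ are conjugate over $\Q$, so $Y_z$ maps bijectively onto $\X_z$. The lifts of the $\mu_{\varphi_j}$ to $Y$ converge to the lift $\tilde\mu$ of $\mu$, and $\tilde\mu(Y_z)=\mu(\X_z)\in(0,1]$.

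There are infinitely many primes $p\notin S$ for which $\zeta$ is $p$-integral and its minimal polynomial splits into distinct linear factors modulo $p$. For such $p$, the lattice $\Z_p^n$ is the direct sum of the eigenlattices of $\zeta$. Let $P$ be the stabilizer of one eigenspace, of dimension $k$. Let $M\subseteq P$ be the subgroup that also stabilizes the sum of the other eigenspaces. After a change of basis over $\Z_p$, the groups $P$ and $M$ are standard, and $G_\zeta\subseteq M$.

Formula \eqref{eq:tau}, with $G_\zeta$ in place of $P(\Q)$, now realizes $L^2(Y)$ as the space $\HH$ of Section~\ref{sec:typeA}. The usual Hecke operators are the $T_m$ with $\chi=1$ and $\Lambda=1$. The polynomial in Proposition~\ref{prop:local} then has bounded coefficients and satisfies $|R(0)|\gg1$. So there is $c_4>0$, depending only on $n$, such that
\begin{equation}\label{eq:lower}
 \|Uf\|\geq c_4-p^C\eps^c
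\end{equation}
for every unit vector $f$ that is an eigenvector of all $T_m$ up to an error $\eps$.

Let $Y^p=\{g\mid g_p\in MK_p\}$, an open and closed subset of $Y$. The value $UF(y)$ involves the $p^{k(n-k)}$ points $yvu$ with $v\in N(\Z_p)/uN(\Z_p)u^{-1}$. If the component of $y$ at $p$ lies in $Mv_0$, with $v_0\in N$, then $yvu\in Y^p$ only if $v_0v\in uN(\Z_p)u^{-1}$. So at most one of these points lies in $Y^p$, and the Cauchy--Schwarz inequality gives $\|U1_{Y^p}\|\leq p^{-1/2}$.

Every point of $Y$ lies in $Y^p$ for all but finitely many of our primes. By dominated convergence we can therefore fix $p$ with
\[
 p^{-1/2}<c_4/4,\qquad \tilde\mu(Y_z\smallsetminus Y^p)<(c_4/4)^2\tilde\mu(Y_z).
\]

Let $\psi\in C_c(Y)$ and $f_j=\psi\varphi_j$. Write $y'\sim y$ if $y'$ is a neighbor of $y$ for one of the $T_m$, and let $\lambda_{m,j}$ be the eigenvalues of $\varphi_j$. By the Cauchy--Schwarz inequality,
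\[
 \limsup_{j\to\infty}\|(T_m-\lambda_{m,j})f_j\|^2\leq p^C\int_Y\sum_{y'\sim y}|\psi(y)-\psi(y')|^2\,d\tilde\mu(y).
\]
First let $\psi$ decrease to the indicator function of a compact set $Y_0\subseteq Y_z$. The limiting integrand is bounded and vanishes outside $Y_z$, because $Y_z$ is a union of Hecke orbits. Then let $Y_0$ increase to $Y_z$. As $\tilde\mu(Y_z)$ is finite, the integral tends to zero. In the same iterated limit,
\[
 \|f_j\|^2\to\tilde\mu(Y_z),\qquad \|1_{Y\smallsetminus Y^p}f_j\|^2\to\tilde\mu(Y_z\smallsetminus Y^p).
\]
We obtain unit vectors $f$, with $\eps$ arbitrarily small, for which
\[
 \|Uf\|\leq p^{-1/2}+\|1_{Y\smallsetminus Y^p}f\|\leq c_4/2.
\]
This contradicts \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Let $\mu$ be as in part (1). By Theorem~A it is a probability measure. We use two results.
\begin{itemize}
\item If an $A$-invariant probability measure on $\X$ is a limit of measures $|\varphi_j|^2dx$ of Hecke eigenfunctions, then each regular $a\in A$ has positive entropy on almost every ergodic component \cite[Theorem~1.1]{ST}.
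\item For $n\geq3$, an $A$-invariant and ergodic probability measure on $\X$ with positive entropy for some $a\in A$ is the $L$-invariant measure on a closed orbit of a closed connected group $L\supseteq A$ \cite[Theorem~1.3]{EKL}.
\end{itemize}
Thus almost every $A$-ergodic component of $\mu$ is the invariant measure on such an orbit $\Gamma gL$. Suppose that $L\neq\SL_n(\R)$.

The Lie algebra of $L$ is the sum of that of $A$ and of the root spaces $(i,j)$ for a transitive relation on $\{1,\dots,n\}$. Since $L$ contains the lattice $\Gamma_L=L\cap g^{-1}\Gamma g$, it is unimodular, and so the relation is symmetric. Hence $L$ is block diagonal up to a permutation, with at least two blocks. The commutant of $g\Gamma_Lg^{-1}$ is thus larger than the scalars, and it is defined over $\Q$. So there is a non-scalar matrix $z$ that commutes with $\Gamma_L$ and for which $gzg^{-1}$ is rational.

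The map $\Gamma_Ly\mapsto y^{-1}zy$ sends the invariant measure on $\Gamma_L\backslash L$ to a probability measure on matrices that is invariant under conjugation by $A$. By Poincar\'e recurrence this measure is supported on diagonal matrices. So $y^{-1}zy$ is diagonal for all $y\in L$. Its spectrum is fixed and $L$ is connected, so it equals $z$. Therefore $z$ is diagonal with algebraic entries, and $\Gamma gL\subseteq\X_z$.

There are only countably many such $z$. By Proposition~\ref{prop:noncon} we have $L=\SL_n(\R)$ for almost every component. This proves (1).

For (2) we use the equivariant microlocal lift \cite[Theorem~1.6]{SV1}. Every subsequence of $(\psi_j)$ has a further subsequence for which there are unit vectors $\varphi_j$, in the representations of $\SL_n(\R)$ generated by the $\psi_j$, with the following property. The measures $\mu_{\varphi_j}$ converge to an $A$-invariant measure whose projection is the limit of $|\psi_j|^2\,d\mathrm{vol}$. The $\varphi_j$ are Hecke forms, so by (1) this limit is the uniform probability measure.
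\end{proof}

\begin{thebibliography}{ELMV12}

\bibitem[And87]{And} A.~N. Andrianov, \emph{Quadratic forms and Hecke operators}, Grundlehren Math. Wiss. 286, Springer, 1987.

\bibitem[Art78]{ArthurT} J.~Arthur, \emph{A trace formula for reductive groups I}, Duke Math. J. \textbf{45} (1978), 911--952.

\bibitem[Art89]{ArthurU} J.~Arthur, \emph{Unipotent automorphic representations: conjectures}, Ast\'erisque \textbf{171--172} (1989), 13--71.

\bibitem[Art13]{ArthurE} J.~Arthur, \emph{The endoscopic classification of representations}, Amer. Math. Soc. Colloq. Publ. 61, 2013.

\bibitem[Aub95]{Aubert} A.-M. Aubert, \emph{Dualit\'e dans le groupe de Grothendieck de la cat\'egorie des repr\'esentations lisses de longueur finie d'un groupe r\'eductif $p$-adique}, Trans. Amer. Math. Soc. \textbf{347} (1995), 2179--2189.

\bibitem[BM94]{BM} D.~Barbasch and A.~Moy, \emph{Whittaker models with an Iwahori fixed vector}, Contemp. Math. \textbf{177} (1994), 101--105.

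\bibitem[Ber84]{Bern} J.~Bernstein, \emph{$P$-invariant distributions on $\GL(N)$ and the classification of unitary representations of $\GL(N)$ (non-Archimedean case)}, Lecture Notes in Math. 1041, Springer, 1984, 50--102.

\bibitem[BZ77]{BZ} I.~N. Bernstein and A.~V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups I}, Ann. Sci. \'Ecole Norm. Sup. \textbf{10} (1977), 441--472.

\bibitem[Cas80]{Cass} W.~Casselman, \emph{The unramified principal series of $p$-adic groups I}, Compositio Math. \textbf{40} (1980), 387--406.

\bibitem[CL19]{CL} G.~Chenevier and J.~Lannes, \emph{Automorphic forms and even unimodular lattices}, Ergeb. Math. Grenzgeb. 69, Springer, 2019.

\bibitem[dFST]{dFST} A.~de Faveri and Z.~Shem-Tov, \emph{Non-escape of mass for arithmetic quantum limits on hyperbolic $4$-manifolds}, arXiv:2405.04221.

\bibitem[EKP15]{EKP} M.~Einsiedler, S.~Kadyrov, and A.~Pohl, \emph{Escape of mass and entropy for diagonal flows in real rank one situations}, Israel J. Math. \textbf{210} (2015), 245--295.

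\bibitem[EKL06]{EKL} M.~Einsiedler, A.~Katok, and E.~Lindenstrauss, \emph{Invariant measures and the set of exceptions to Littlewood's conjecture}, Ann. of Math. \textbf{164} (2006), 513--560.

\bibitem[ELMV12]{ELMV} M.~Einsiedler, E.~Lindenstrauss, Ph. Michel, and A.~Venkatesh, \emph{The distribution of closed geodesics on the modular surface, and Duke's theorem}, Enseign. Math. \textbf{58} (2012), 249--313.

\bibitem[Ess66]{Esseen} C.-G. Esseen, \emph{On the Kolmogorov--Rogozin inequality for the concentration function}, Z. Wahrscheinlichkeitstheorie verw. Gebiete \textbf{5} (1966), 210--216.

\bibitem[Gri90]{Grit} V.~A. Gritsenko, \emph{Expansion of Hecke polynomials of classical groups}, Math. USSR-Sb. \textbf{65} (1990), 333--356.

\bibitem[KL87]{KL} D.~Kazhdan and G.~Lusztig, \emph{Proof of the Deligne--Langlands conjecture for Hecke algebras}, Invent. Math. \textbf{87} (1987), 153--215.

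\bibitem[Lin06]{Lin} E.~Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. \textbf{163} (2006), 165--219.

\bibitem[LW01]{LW} E.~Lindenstrauss and B.~Weiss, \emph{On sets invariant under the action of the diagonal group}, Ergodic Theory Dynam. Systems \textbf{21} (2001), 1481--1500.

\bibitem[MW95]{MW} C.~M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math. 113, 1995.

\bibitem[Mor]{Mor} R.~Mor, \emph{Bounding entropy for one-parameter diagonal flows on $\SL_d(\R)/\SL_d(\Z)$ using linear functionals}, arXiv:2302.07122.

\bibitem[Ree02]{Reeder} M.~Reeder, \emph{Isogenies of Hecke algebras and a Langlands correspondence for ramified principal series representations}, Represent. Theory \textbf{6} (2002), 101--126.

\bibitem[ST]{ST} Z.~Shem-Tov, \emph{Positive entropy using Hecke operators at a single place}, arXiv:2002.08057.

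\bibitem[STS]{STS} Z.~Shem-Tov and L.~Silberman, \emph{Homogeneity of arithmetic quantum limits for hyperbolic $4$-manifolds}, arXiv:2402.18218.

\bibitem[SV07]{SV1} L.~Silberman and A.~Venkatesh, \emph{On quantum unique ergodicity for locally symmetric spaces}, Geom. Funct. Anal. \textbf{17} (2007), 960--998; numbering as in arXiv:math/0407413.

\bibitem[SV]{SV2} L.~Silberman and A.~Venkatesh, \emph{Entropy bounds and quantum unique ergodicity for Hecke eigenfunctions on division algebras}, arXiv:1606.02267.

\bibitem[Sou10]{Sound} K.~Soundararajan, \emph{Quantum unique ergodicity for $\SL_2(\Z)\backslash\mathbb H$}, Ann. of Math. \textbf{172} (2010), 1529--1538.

\bibitem[Zam12]{Zaman} A.~Zaman, \emph{Escape of mass on Hilbert modular varieties}, J. Number Theory \textbf{132} (2012), 1798--1827.

\end{thebibliography}

\end{document}
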